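\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate,fullpage}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[subsection]
\newtheorem{thm}[lem]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\VV}{\mathcal V}
\newcommand{\MM}{\mathcal M}
\newcommand{\HH}{\mathcal H}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\an}{^{\mathrm{an}}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SK}{SK}

\title{Local-global principles for norm groups in several variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

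\begin{document}

\thanks{\textit{Mathematics Subject Classification} (2020): 11E72, 14G12, 19D45 (Primary); 14G22, 16K20 (Secondary).\\
\textit{Key words and phrases}: local-global principles, patching, Milnor $K$-theory, projective homogeneous varieties, reduced norms.}

\begin{abstract}
Let $F$ be a function field in $d$ variables over a complete discretely valued field of characteristic zero. We prove that if a projective homogeneous variety $Y$ over $F$ has local points everywhere, then the Milnor group $K_{d-1}(F)$ is generated by norms from the closed points of $Y$. This extends the Hasse principle for such varieties from curves to every dimension, and the degree $d-1$ is optimal. There is no restriction on the group or on the residue field. For surfaces it follows that locally split algebras have surjective reduced norm and trivial $\SK_1$, and that locally isotropic quadratic forms have surjective spinor norm. The proof combines patching over valued fields of higher rank with a general position argument for symbols.
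\end{abstract}

\maketitle

\section{Introduction}

This paper gives a local-global principle for projective homogeneous varieties over function fields of arbitrary dimension. It is expressed in terms of norms in Milnor $K$-theory, and it has consequences for division algebras, quadratic forms and torsors.

Over a number field, a projective homogeneous variety with points over all completions has a rational point. The theorems of Hasse--Minkowski and Albert--Brauer--Hasse--Noether are special cases. Patching has produced an analog for the function field of a curve over a complete valued field $K$. Harbater, Hartmann and Krashen \cite{HHK09} treated homogeneous varieties under rational groups. Colliot-Th\'el\`ene, Parimala and Suresh \cite{CPS} obtained versions for discrete valuations, Mehmeti \cite{Meh} allowed $K$ to be non-discretely valued, and Gille and Parimala \cite{GP} treated all twisted flag varieties over a discretely valued base. For function fields in two or more variables, the existence of local points no longer implies that of a rational point, even for quadrics \cite{AS}.

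Kato's work \cite{Kato} suggests that the degree of the objects should grow with the dimension. For Galois cohomology of higher degree, local-global principles on curves over $K$ were proved in \cite{HHK14}, and were applied there to torsors by means of cohomological invariants. Such invariants do not control a general homogeneous variety. But every variety $Y$ over a field $F$ carries invariants of higher degree of its own, the norm groups of Kato and Kuzumaki \cite{KK}:
\[N_q(Y)=\sum_{[L:F]<\infty,\ Y(L)\ne\varnothing} N_{L/F}\,K_q(L)\ \subseteq\ K_q(F).\]
Here $K_q$ denotes Milnor $K$-theory. The equality $N_0(Y)=K_0(F)$ says that $Y$ has a zero-cycle of degree one. For a Severi--Brauer variety, $N_1(Y)$ is the group of reduced norms. We determine the degree in which local points force these groups to be everything.

\subsection{Results}

Throughout, $K$ is a complete discretely valued field of characteristic zero, with valuation ring $T$ and arbitrary residue field. For a field $F\supseteq K$, let $\VV_F$ be the set of valuation rings $V$ of $F$, of any rank, such that $V\cap K=T$. Write $F_V$ for the henselization. An $F$-scheme $Y$ is \emph{locally solvable} if $Y(F_V)\neq\varnothing$ for all $V\in\VV_F$. A \emph{projective homogeneous variety} is the variety of parabolic subgroups of a given type in a connected reductive group.

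\begin{thm*}[\ref{main}]
Let $F/K$ be finitely generated of transcendence degree $d\ge1$, and let $Y$ be a locally solvable projective homogeneous variety over $F$. Then
\[N_q(Y)=K_q(F)\quad\text{for all } q\ge d-1.\]
\end{thm*}

For $d=1$ this is the Hasse principle for zero-cycles of degree one, and in that case the proof gives a rational point. The hypothesis is weaker than the customary ones. It holds if $Y$ has points over all rank one completions of $F$, or over the fields $F_P$ attached to the points of the closed fiber of a model (Corollary~\ref{variants}).

The bound cannot be improved for any $K$ and any $d\ge2$: there is a locally solvable conic with $N_{d-2}(Y)\ne K_{d-2}(F)$. For arbitrary locally solvable varieties the optimal bound is $d$ (Corollary~\ref{all varieties} and Proposition~\ref{sharp}).

When $d=2$ the theorem concerns $K_1$, and it takes a classical form.

\begin{thm*}[\ref{surfaces}]
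Let $F$ be the function field of a surface over $K$.
\begin{enumerate}[\rm(a)]
\item If a central simple $F$-algebra $A$ splits over every $F_V$, then $\Nrd(A^\times)=F^\times$ and $\SK_1(A)=0$.
\item If central simple algebras $A$ and $B$ generate the same subgroup of $\Br(F_V)$ for every $V$, then $\Nrd(A^\times)=\Nrd(B^\times)$.
\item If a nondegenerate quadratic form of dimension at least three is isotropic over every $F_V$, then its spinor norm is surjective.
\end{enumerate}
\end{thm*}

The algebra in (a) need not be split, and the form in (c) need not be isotropic. We do not treat base fields $K$ of positive characteristic. Nor do we give a criterion for an individual class to be a norm when $Y$ is not locally solvable.

\subsection{Methods and structure of the manuscript}

We regard the entries of a symbol $\{t_1,\dots,t_{d-1}\}$ as coordinates on the base of a fibration in curves. This point of view is due to Izquierdo \cite{Izq}, who used it for hypersurfaces over complex function fields. Patching along the fibers shows that $Y$ acquires a point after a base extension that is split at every valuation. It remains to see that the symbol is a norm from this extension. That is a problem of the same kind in one dimension less, with a norm variety of an \'etale algebra in place of $Y$.

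The main difficulty comes from valuations of the base that have a nontrivial coarsening trivial on $K$. They have to be included for reasons of compactness. But over their henselizations the Hasse principle for curves fails if $Y$ degenerates along a component of a fiber.

In Section~\ref{patching section} we introduce patching pairs, a notion covering both kinds of varieties, and we prove a Hasse principle for curves over valued fields of higher rank under a good reduction condition. In Section~\ref{several} we show that this condition can always be arranged, by changing the symbol by a multiple and then extracting roots of its entries. The main theorem follows by induction. Section~\ref{applications} contains the applications.

\section{Patching on curves over valued fields}\label{patching section}

For any valuation ring $R$ of a field $M$, we write $\mm_R$ for its maximal ideal and $M_R$ for the henselization of $M$. We use the following standard facts; see \cite{EP}. A composite valuation is henselian if and only if both of its constituents are. If $L$ has finite transcendence degree over $K$, then every $V\in\VV_L$ has finite rank and countable value group. Finally, let $L$ be henselian of rank one. Then a smooth $L$-variety with a point over the completion of $L$ has an $L$-point, as one sees from \'etale coordinates and Krasner's Lemma.

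\subsection{Patching pairs}

Let $S$ be a finite group scheme over $K$. Suppose that it acts on a smooth, geometrically integral, quasi-projective $K$-variety $Y_0$ and on a projective $K$-scheme $Z_0$. If $P$ is an $S$-torsor over a $K$-algebra, we write $Y_P$ and $Z_P$ for the twists by $P$.

\begin{defn}
We call $(Y_0,Z_0)$ a \emph{patching pair} if the following hold for every field $L\supseteq K$ and every $S$-torsor $P$ over $L$.
\begin{enumerate}
\item[(P1)] If $Z_P(L)\ne\varnothing$, then $Y_P(L)\ne\varnothing$.
\item[(P2)] If $Y_P(L)\neq\varnothing$, then there is a smooth $L$-morphism $\phi:A\to Y_P$, with $A$ a non-empty open subset of an affine space, such that $A(L')\to\phi(A)(L')$ is surjective for every field $L'\supseteq L$ with $Z_P(L')\neq\varnothing$.
\end{enumerate}
\end{defn}

\begin{lem}\label{flag pair}
Let $Y$ be a projective homogeneous variety over a field $F\supseteq K$. Then there are a patching pair with $Y_0=Z_0$ and a torsor $P$ over $F$ such that $Y\cong Y_P$.
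\end{lem}

\begin{proof}
We may assume that $Y$ is a variety of parabolic subgroups of an adjoint group $G$. Let $G_0$ be the split form over $K$, and $Y_0$ its variety of parabolic subgroups of the same type. Then $Y$ is the twist of $Y_0$ by a torsor under the subgroup $\mathcal G\subseteq\Aut(G_0)$ that preserves this type. Any such twist having a rational point contains an affine space as an open subset, namely a big cell. So $(Y_0,Y_0)$ is a patching pair for every finite subgroup $S\subseteq\mathcal G$.

It remains to reduce the structure group to a finite subgroup, which we do as in \cite{CGR}. Since $G$ has a maximal torus, the torsor comes from a torsor $Q$ under the normalizer $\mathcal N\subseteq\mathcal G$ of a split maximal torus $H_0$. Let $n$ be the order of $\mathcal N/H_0$, and let $H$ be the twist of $H_0$ by $Q$. The Tits extension of the Weyl group, the diagram automorphisms in $\mathcal G$, and $H_0[2]$ together generate a finite subgroup $S_1$. It surjects onto $\mathcal N/H_0$ with kernel $H_0[2]$. Put $S=S_1\cdot H_0[2n]$. Then $Q/S_1$ is a torsor under $H/H[2]\cong H$, and $Q/S$ is its push-forward under multiplication by $n$. Since $n$ kills $H^1(F,H)$, the variety $Q/S$ has an $F$-point, which gives the reduction.
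\end{proof}

\begin{lem}\label{norm pair}
Let $F'$ be an \'etale algebra of degree $n\geq 1$ over a field $F\supseteq K$, and let $c\in F^\times$. Then there are a patching pair and a torsor $P$ over $F$ such that $Z_P=\Spec F'$ and $Y_P$ is the variety $N_{F'/F}(z)=c$.
\end{lem}

\begin{proof}
Let $Y_0\subset\Gm^n$ be the torus $z_1\cdots z_n=1$ and let $Z_0=\{1,\dots,n\}$. Let $S=\mathfrak S_n\times\mu_n$, where $\mu_n$ acts on $Y_0$ by scalars and on $Z_0$ trivially. An $S$-torsor over a field amounts to an \'etale algebra of degree $n$ and a class $c$ modulo $n$-th powers, and the twists are as stated. If the algebra has the ground field as a factor, then $(c,1)$ has norm $c$. This gives (P1).

For (P2), consider the $\mathfrak S_n$-equivariant homomorphism
\[\Gm^{n\times n}\to Y_0,\qquad (w_{ij})\mapsto\Bigl(\prod\nolimits_j w_{ij}w_{ji}^{-1}\Bigr)_i.\]
An index $k$ determines a section, by putting $w_{ik}=z_i$ and all other entries equal to $1$. So the homomorphism is surjective, hence smooth, and its twist has a section over any field where $Z_P$ has a point. The source of the twist is a quasi-trivial torus, which is open in an affine space. We obtain $\phi$ by translating by a rational point of $Y_P$.
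\end{proof}

For the rest of this section we fix a patching pair.

\subsection{Curves over complete fields}

Let $L\supseteq K$ be a field that is complete for a nontrivial non-archimedean absolute value with countable value group. The absolute value is allowed to be trivial on $K$. Let $C$ be a smooth projective geometrically connected $L$-curve, with function field $M$ and Berkovich space $C\an$. We write $\MM$ for the sheaf of meromorphic functions and $\HH(x)$ for the completed residue field at $x$.

By \cite[\S2]{Meh}, every open cover of $C\an$ has a finite \emph{nice} refinement. This consists of connected affinoid domains $U$, none contained in another, any two of which meet in finitely many points of type~3. A point of type~3 has only two branches, so it lies on at most two of the domains. We thus get a connected graph whose vertices are the domains $U$ and whose edges are the intersection points $\eta$. Each edge $\eta$ has two vertices, which we label $l(\eta)$ and $r(\eta)$.

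Let $D$ be an effective divisor with $H^1(C,\OO(D))=0$, and put $B_U=H^0(U,\OO(D))\subseteq\MM(U)$. By Tate acyclicity and GAGA, the \v Cech differential
\[\delta:\prod_U B_U\to\prod_\eta\HH(\eta),\qquad (\delta u)_\eta=u_{l(\eta)}-u_{r(\eta)},\]
is a surjection of Banach $L$-spaces with kernel $H^0(C,\OO(D))$; cf.\ \cite[\S1]{Meh}. Letting $D$ grow, we see that $M$ is the inverse limit of the fields $\MM(U)$ and $\HH(\eta)$.

The next result adapts the factorization arguments of \cite{HHK09}, \cite{Kra}, \cite{Meh} and \cite{GP}. We use the charts of (P2) in place of a group action.

\begin{prop}\label{complete curves}
Let $P$ be an $S$-torsor over $M$. Suppose that $Y_P(\MM_x)\neq\varnothing$ for every $x\in C\an$, and that $Z_P(\HH(\eta))\ne\varnothing$ for every point $\eta$ of type~$3$. Then $Y_P(M)\neq\varnothing$.
\end{prop}

\begin{proof}
Write $Y=Y_P$ and $n=\dim Y$. The local points spread out to neighborhoods, so there is a nice cover with $Y(\MM(U))\ne\varnothing$ for all $U$. Let $\phi_U:A_U\to Y$ be as in (P2), over the field $\MM(U)$. Scale the norms on the spaces $B_U$ so that the restrictions to the fields $\HH(\eta)$ have norm at most~$1$, and use maximum norms on products. By the open mapping theorem there is a constant $c\geq 1$ such that every $w$ has a preimage under $\delta$ of norm at most $c|w|$. Put $\epsilon=1/(2c)$.

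For each edge $\eta$, choose a point $y_\eta\in Y(\HH(\eta))$ in the images of both $\phi_{l(\eta)}$ and $\phi_{r(\eta)}$. This is possible since those images are dense open subsets and rational points are dense in $A_{l(\eta)}$. Choose \'etale coordinates $\psi_\eta$ centered at $y_\eta$. They are injective on a neighborhood $O_\eta$ of $y_\eta$ in $Y(\HH(\eta))$.

Let $U$ be a vertex of $\eta$. By (P2) we can lift $y_\eta$ to $a_{U,\eta}\in A_U(\HH(\eta))$. For a point $a$ of $A_U$, a matrix $g$ with $n$ columns, and $u\in\HH(\eta)^n$, set
\[e_{U,\eta}(a,g,u)=\psi_\eta\phi_U(a+gu)-u.\]
As $\phi_U$ is smooth, there is a matrix $g_{U,\eta}$ such that this rational map and its derivative in $u$ both vanish at $(a_{U,\eta},g_{U,\eta},0)$. Hence there is a $\rho>0$ with the following property, for all pairs $(U,\eta)$. If $(a,g)$ is close to $(a_{U,\eta},g_{U,\eta})$, then on the ball $|u|\le\rho$ the point $\phi_U(a+gu)$ is defined and lies in $O_\eta$, and $e_{U,\eta}$ is $\epsilon$-Lipschitz in $u$.

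By weak approximation, $M$ is dense in $\prod_\eta\HH(\eta)$. So for each $U$ we can choose one pair $(a_U,g_U)$ with entries in $M$ that is this close to $(a_{U,\eta},g_{U,\eta})$ at every edge $\eta$ of $U$, and that satisfies $|e_{U,\eta}(a_U,g_U,0)|\le\epsilon\rho$. For $u\in\prod_UB_U^n$ of norm at most $\rho$, put
\[\Phi(u)_\eta=e_{r,\eta}(a_r,g_r,u_r)-e_{l,\eta}(a_l,g_l,u_l),\qquad l=l(\eta),\ r=r(\eta).\]
Then $\Phi$ is $\epsilon$-Lipschitz and $|\Phi(0)|\le\epsilon\rho$.

We solve $\delta u=\Phi(u)$ by iteration. Start with $u^{(0)}=0$, and let $u^{(j+1)}-u^{(j)}$ be a preimage of $w_j=\Phi(u^{(j)})-\delta u^{(j)}$ of norm at most $c|w_j|$. For $j\geq 1$ we have $w_j=\Phi(u^{(j)})-\Phi(u^{(j-1)})$. By induction $|u^{(j+1)}-u^{(j)}|\le\rho/2^{j+1}$, and the limit $u$ is a solution.

The points $\phi_U(a_U+g_Uu_U)\in Y(\MM(U))$ now agree over every edge. Since the graph is connected, they lie in a common affine open subset of $Y$. Their coordinates patch to elements of $M$.
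\end{proof}

\subsection{Curves over henselian fields of higher rank}

Let $L$ have finite transcendence degree over $K$, and suppose that $L$ is henselian for some $V\in\VV_L$. Let $M/L$ be finitely generated of transcendence degree one. We call a valuation ring $R$ of $M$ \emph{relevant} if $V\subseteq R\cap L\neq L$.

\begin{thm}\label{higher rank}
Let $P$ be an $S$-torsor over $M$. Suppose that every relevant valuation ring $R$ satisfies at least one of the following conditions.
\begin{enumerate}[\rm(a)]
\item $Z_P(M_R)\neq\varnothing$.
\item $R$ contains $K$, the residue field of $R$ is transcendental over that of $R\cap L$, and $P$ extends to an $S$-torsor over $R$.
\end{enumerate}
Then $Y_P(M)\ne\varnothing$.
\end{thm}

\begin{proof}
We use induction on the transcendence degree of $L/K$. Replacing $L$ by its algebraic closure in $M$, we may assume that $M=L(C)$ with $C$ smooth, projective and geometrically connected. Let $W$ be the rank one coarsening of $V$.

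We claim that $Y_P(M_R)\ne\varnothing$ whenever $R\cap L=W$. In case (a) this is (P1). Suppose that (b) holds. Let $\bar L$ and $\bar M$ be the residue fields of $W$ and $R$, and let $\bar P$ be the reduction of $P$. Since $W$ is nontrivial and contains $K$, the field $\bar L$ has smaller transcendence degree over $K$ than $L$ does. It is henselian for $V/\mm_W\in\VV_{\bar L}$. The extension $\bar M/\bar L$ is finitely generated of transcendence degree one, because $R$ extends a Gauss valuation on a subfield $L(y)$ over which $M$ is finite.

Let $\bar R$ be a relevant valuation ring of $\bar M$. Its inverse image $R_1\subseteq R$ is a relevant valuation ring of $M$. If $R_1$ satisfies (b), then so does $\bar R=R_1/\mm_R$. Suppose that $R_1$ satisfies (a). Henselization commutes with quotients, so $M_{R_1}$ has a valuation ring that dominates $R$ and has residue field $\bar M_{\bar R}$. Since $Z_P$ is proper over $R$, it follows that $\bar R$ satisfies (a). Thus the inductive hypothesis applies, and $Y_{\bar P}(\bar M)\ne\varnothing$. As $Y_P$ is smooth over $R$, Hensel's Lemma proves the claim.

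Now let $\wh L$ be the completion at $W$, and let $x\in(C_{\wh L})\an$. The field $\MM_x$ is henselian for a valuation extending that of $\wh L$. Indeed, if $x$ is not a rigid point, then $\OO_x$ is itself a henselian valued field. If $x$ is rigid, then $\OO_x$ is a henselian discrete valuation ring whose residue field is finite over $\wh L$, and we take the composite valuation. (See \cite[Theorems 2.1.5 and 2.3.3]{Ber}.) Therefore $\MM_x$ contains $M_R$ for some $R$ with $R\cap L=W$, and $Y_P(\MM_x)\neq\varnothing$ by the claim. If $x$ has type~3, then the residue field of $R$ is algebraic over that of $W$. So (a) holds, and $Z_P(\HH(x))\ne\varnothing$. Proposition~\ref{complete curves} now gives a point of $Y_P$ over $\wh L(C)$.

This point spreads out to a section of a model of $Y_P$ over an open subset of $C\times\Spec B$, for some finitely generated $L$-subalgebra $B\subset\wh L$. After localizing, $B$ is smooth and the open subset surjects onto $\Spec B$. Since $L$ is henselian for $W$, the variety $\Spec B$ has an $L$-point. Specializing there gives a point over $M$.
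\end{proof}

\section{Function fields in several variables}\label{several}

We use the transitivity of norms in Milnor $K$-theory, the projection formula, and compatibility with base change \cite[\S7.3]{GS}. In particular $N_*(Y)$ is an ideal of $K_*(F)$, and it contains the degree of every closed point of $Y$. The $K$-groups of an \'etale algebra are the sums of those of its factors.

\subsection{Locally split algebras}

Let $E\supseteq K$ be a field. An \'etale $E$-algebra $E'$ is \emph{locally split} if $\Spec E'$ is locally solvable, i.e.\ if $E'$ maps to $E_V$ for every $V\in\VV_E$. A monic polynomial $g\in E[z]$ is a \emph{Hensel polynomial} for a valuation ring $V$ if $g\in V[z]$, $g(0)\in\mm_V$ and $g'(0)\in V^\times$. Such a polynomial has a simple root in $E_V$.

\begin{lem}\label{compactness}
For each $V\in\VV_E$, let $E(V)$ be a finite extension of $E$ inside $E_V$. Then there are monic irreducible polynomials $g_1,\dots,g_r\in E[z]$ such that
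\begin{enumerate}[\rm(i)]
\item each field $E[z]/(g_j)$ contains a copy of some $E(V)$, and
\item for each $V\in\VV_E$, some $g_j$ is a Hensel polynomial for $V$.
\end{enumerate}
In particular, $\prod_jE[z]/(g_j)$ is locally split.
\end{lem}

\begin{proof}
The henselization of $V$ is a filtered union of local rings of standard \'etale neighborhoods. So $E(V)\subseteq E(\theta)$, where $\theta$ is the root in the maximal ideal of some Hensel polynomial for $V$. Since $V$ is integrally closed, the minimal polynomial $g_V$ of $\theta$ is again a Hensel polynomial for $V$. Now $\VV_E$ is a closed subset of the compact space $\{0,1\}^E$ of subsets of $E$. The valuation rings for which $g_V$ is a Hensel polynomial form an open neighborhood of $V$, and finitely many of these neighborhoods cover $\VV_E$.
\end{proof}

\subsection{Symbols in general position}

The entries of a symbol may have common zeros and poles, so the fibration that they define can have fibers of large dimension. The next lemma does not remove these. It gives a dichotomy that matches the two conditions of Theorem~\ref{higher rank}. The dimension count is of the kind used in Suslin's equidimensionality theorem \cite{Sus}.

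\begin{lem}\label{general position}
Let $X$ be a smooth projective geometrically integral $K$-variety of dimension $d\ge2$, and let $D$ be a strict normal crossings divisor. Let $f_1,\dots,f_{d-1}$ be units on $X\smallsetminus D$ and let $m\geq1$. Then there are $u_i\in K(X)^\times$, a strict normal crossings divisor $D'\supseteq D$, and an integer $n\ge1$ with the following properties. The functions $t_i=f_iu_i^m$ are algebraically independent over $K$, and every point $x$ of the scheme $X$ satisfies at least one of these conditions:
\begin{enumerate}[\rm(i)]
\item If $s$ is a local equation at $x$ of a component of $D'$, then $s^n$ is a unit times a Laurent monomial in the $t_i$.
\item The residue field $\kappa(x)$ is algebraic over the field generated over $K$ by the values of the Laurent monomials in the $t_i$ that are units at $x$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Gamma$ be the space of sections of the $d$-th power of a very ample line bundle. Its restriction to an irreducible subvariety of $X_{\bar K}$ of positive dimension has dimension at least $d+1$. We take $u_i=\alpha_i/\beta_i$ with $\alpha_i,\beta_i\in\Gamma$, and let $D'$ be the sum of $D$ and the divisors of these sections. Since $K$ is infinite, it is enough to show that a general choice works. By Bertini's theorem $D'$ has strict normal crossings for a general choice. The differentials $\mathrm d\log t_i$ are then also independent at a given geometric point outside $D$, so the $t_i$ are algebraically independent.

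The \emph{type} of a point $x$ records which components of $D$ contain $x$ and which of the sections $\alpha_i,\beta_i$ vanish at $x$. There are finitely many types. Fix one, involving $k$ divisors in all. The locus of points of this type is empty or of dimension $e=d-k$. Taking the orders of a monomial $t^\lambda$ along the $k$ divisors defines a homomorphism $\Z^{d-1}\to\Z^k$. It depends only on the type, and not on the chosen sections. Its kernel $\Lambda$ consists of the exponents of the monomials that are units at $x$.

If the cokernel is finite, then (i) holds for any $n$ that kills it. We choose one $n$ for all such types. Otherwise $\Lambda$ has rank at least $e$, and we will show that (ii) holds. This is clear if $e=0$, so let $e\geq 1$.

By row reduction there are indices $i_1,\dots,i_e$ and vectors $\lambda_1,\dots,\lambda_e\in\Lambda$ such that the $i_b$-th coordinate of $\lambda_a$ is positive for $a=b$ and zero for $a\neq b$. If the type requires $\alpha_i$ or $\beta_i$ to vanish, then the $i$-th coordinate is zero on all of $\Lambda$. So the type does not require this for any of $i_1,\dots,i_e$. It suffices to prove that, for general sections, the map
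\[\mu=(t^{\lambda_1},\dots,t^{\lambda_e})\]
from the locus of points of this type to $\Gm^e$ is quasi-finite.

The set of choices for which this fails is constructible. So we may work over $\bar K$, fix general values of all the sections other than $\alpha_{i_1},\dots,\alpha_{i_e}$, and show that the bad values of these $e$ sections are not dense in $\Gamma^e$. Let $\Sigma$ be the locally closed set defined by those conditions of the type that do not involve $\alpha_{i_1},\dots,\alpha_{i_e}$. Then $\dim\Sigma\le e$, and
\[t^{\lambda_a}=h_a\cdot(\alpha_{i_a}/\beta_{i_a})^{n_a},\]
where $n_a>0$ and $h_a$ is a fixed function that is a unit along $\Sigma$.

Fix $\tau\in\Gm^e(\bar K)$, and suppose that the equations $t^{\lambda_a}=\tau_a$ define a subset of $\Sigma$ of positive dimension. Then for some $a$, the $a$-th equation holds identically on a positive-dimensional component of the set defined by the preceding equations. Given $\alpha_{i_1},\dots,\alpha_{i_{a-1}}$, there are finitely many such components. On each of them, the $a$-th equation determines the restriction of $\alpha_{i_a}$ up to an $n_a$-th root of unity. Hence $\alpha_{i_a}$ lies in a finite union of affine subspaces of $\Gamma$ of codimension at least $d+1$. So the choices that are bad for $\tau$ have codimension at least $d+1$ in $\Gamma^e$. Letting $\tau$ vary, we find that all the bad choices have codimension at least $d+1-e>0$.
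\end{proof}

\subsection{Local-global principles with respect to valuations}

\begin{thm}\label{induction}
Let $F/K$ be finitely generated of transcendence degree $d$.
\begin{enumerate}
\item[$(\mathrm A_d)$] If $F'$ is a locally split \'etale $F$-algebra, then the norm $K_d(F')\to K_d(F)$ is surjective.
\item[$(\mathrm B_d)$] Suppose that $d\geq1$. Let $(Y_0,Z_0)$ be a patching pair, and let $P$ be an $S$-torsor over $F$ such that $Z_P$ is locally solvable. Then $N_{d-1}(Y_P)=K_{d-1}(F)$.
\end{enumerate}
\end{thm}

\begin{proof}
Assertion $(\mathrm A_0)$ holds because a finite extension of $K$ is henselian. Assertion $(\mathrm B_1)$ follows from Theorem~\ref{higher rank} with $L=K$, which gives a rational point.

\smallskip
\emph{Proof that $(\mathrm B_d)$ implies $(\mathrm A_d)$.} The group $K_d(F)$ is generated by products $\omega\cdot\{c\}$ with $\omega\in K_{d-1}(F)$ and $c\in F^\times$. By $(\mathrm B_d)$ and Lemma~\ref{norm pair} we can write $\omega=\sum_iN_{L_i/F}(\omega_i)$, where $c$ is the norm to $L_i$ of some $z_i\in (F'\otimes_FL_i)^\times$. Then
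\[\omega\cdot\{c\}=\sum_iN_{F'\otimes L_i/F}(\omega_i\cdot\{z_i\}),\]
and each of these norms factors through $K_d(F')$.

\smallskip
\emph{Proof that $(\mathrm A_{d-1})$ implies $(\mathrm B_d)$, for $d\geq 2$.} We may replace $K$ by its algebraic closure in $F$. Write $Y=Y_P$ and $Z=Z_P$, and let $m$ be the degree of a closed point of $Y$. Given $f_1,\dots,f_{d-1}\in F^\times$, we must show that their symbol lies in $N_{d-1}(Y)$.

\smallskip
\emph{Step 1: choice of a fibration.} By Lemma~\ref{compactness} there are monic irreducible polynomials $g_1,\dots,g_r\in F[z]$ such that $Z$ has a point over each $F[z]/(g_j)$, and such that every member of $\VV_F$ has some $g_j$ as a Hensel polynomial. By resolution of singularities, $F$ has a smooth projective $K$-model $X$ with a strict normal crossings divisor $D$ such that:
\begin{itemize}
\item every coefficient of every $g_j$ defines a morphism $X\to\mathbb P^1$;
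\item the $f_i$ are units on $X\smallsetminus D$, and $P$ extends to a torsor over $X\smallsetminus D$.
\end{itemize}
Let $t_i$, $D'$ and $n$ be given by Lemma~\ref{general position}. The symbol $\omega=\{t_1,\dots,t_{d-1}\}$ is congruent to $\{f_1,\dots,f_{d-1}\}$ modulo $m$, so it suffices to treat $\omega$.

Let $\nu$ be the order of $S$. Put
\[E=K(t_1,\dots,t_{d-1}),\qquad E_1=K(\theta_1,\dots,\theta_{d-1}),\qquad \theta_i^{\,n\nu}=-t_i.\]
Repeated use of the projection formula gives
\begin{equation}\label{root norm}
\omega=N_{E_1/E}\{-\theta_1,\dots,-\theta_{d-1}\}\quad\text{in } K_{d-1}(E).
\end{equation}

\smallskip
\emph{Step 2: points on the fibers.} Let $V\in\VV_{E_1}$ and $L=(E_1)_V$. We claim that $Y(F\otimes_EL)\ne\varnothing$. The algebra $F\otimes_EL$ is a finite product of function fields in one variable over $L$. Let $M$ be one of them. We check that every relevant valuation ring $R$ of $M$ satisfies one of the conditions of Theorem~\ref{higher rank}.

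If $R\cap K=T$, then $R\cap F\in\VV_F$, and (a) holds by hypothesis. Otherwise $R\supseteq K$, and $R$ has a center $x$ on $X$. Let $\bar M$ and $\bar L$ be the residue fields of $R$ and $R\cap L$. The field $\bar L$ is henselian for a valuation extending that of $K$. Both $\bar L$ and $\kappa(x)$ are subfields of $\bar M$, and there are two cases.

Suppose first that every element of $\kappa(x)$ is algebraic over $\bar L$. Then the compositum $L_1=\bar L\,\kappa(x)$ is henselian for some $V_1\in\VV_{L_1}$. Extend $V_1$ to $\bar M$, take the inverse image in $R$, and intersect with $F$. This gives a member of $\VV_F$, for which some $g_j$ is a Hensel polynomial. The coefficients of $g_j$ lie in $R$ and define morphisms to $\mathbb P^1$, so they lie in $\OO_{X,x}$. Hence the reduction of $g_j$ modulo $\mm_R$ has coefficients in $L_1$, and it is a Hensel polynomial for $V_1$. It therefore has a simple root in $L_1\subseteq\bar M$, which lifts to a root of $g_j$ in $M_R$. Thus $Z(M_R)\neq\varnothing$, and (a) holds.

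Suppose instead that $\kappa(x)$ contains an element transcendental over $\bar L$. The monomials in the $t_i$ lie in $L$, so the values of those that are units at $x$ lie in $\bar L$. Hence condition (ii) of Lemma~\ref{general position} fails, and condition (i) holds. Let $s_1,\dots,s_k$ be local equations of the components of $D$ through $x$. The value of each $t_i$ is divisible by $n\nu$ in the value group of $R$. By (i), the value of each $s_j$ is then divisible by $\nu$. As $R$ has residue characteristic zero, each $s_j$ is a $\nu$-th power in the strict henselization of $R$. By Abhyankar's Lemma \cite[XIII, \S5]{SGA1}, the torsor $P$ becomes trivial over $\OO^{\mathrm{sh}}_{X,x}[s_1^{\pm1/\nu},\dots,s_k^{\pm1/\nu}]$. So it becomes trivial over the fraction field of the strict henselization of $R$. This means that $P$ extends to $R$, and (b) holds.

Theorem~\ref{higher rank} now proves the claim.

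\smallskip
\emph{Step 3: descent along the base.} The point found in Step~2 is defined over $F\otimes_EE_1(V)$ for some finite extension $E_1(V)$ of $E_1$ inside $L$. Lemma~\ref{compactness} gives a locally split \'etale $E_1$-algebra $E'$ with $Y(F\otimes_EE')\ne\varnothing$. By $(\mathrm A_{d-1})$ for the field $E_1$, together with \eqref{root norm}, we have $\omega=N_{E'/E}(\omega')$ for some $\omega'\in K_{d-1}(E')$. After base change to $F$, the symbol $\omega$ is a norm from the \'etale algebra $F\otimes_EE'$. Since $Y$ has a point over every factor of this algebra, $\omega\in N_{d-1}(Y)$.
\end{proof}

\begin{thm}[Local-Global Principle]\label{main}
Let $F/K$ be finitely generated of transcendence degree $d\ge1$, and let $Y$ be a locally solvable projective homogeneous variety over $F$. Then $N_q(Y)=K_q(F)$ for all $q\geq d-1$.
\end{thm}

\begin{proof}
For $q=d-1$, combine Lemma~\ref{flag pair} with $(\mathrm B_d)$. The other cases follow because $N_*(Y)$ is an ideal.
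\end{proof}

\begin{cor}\label{all varieties}
With $F$ as above, let $Y$ be any locally solvable $F$-scheme of finite type. Then $N_q(Y)=K_q(F)$ for all $q\ge d$.
\end{cor}

\begin{proof}
By Lemma~\ref{compactness}, $Y$ has a point over a locally split algebra. Apply $(\mathrm A_d)$.
\end{proof}

\subsection{Local-global principles with respect to points and completions}

If $\wh X$ is a normal proper $T$-model of $F$ and $P$ is a point of its closed fiber, let $F_P$ be the fraction field of the complete local ring at $P$.

\begin{cor}\label{variants}
Let $F/K$ be finitely generated of transcendence degree $d\geq 1$, and let $Y$ be a projective homogeneous variety over $F$. Then $N_{d-1}(Y)=K_{d-1}(F)$ in each of the following cases.
\begin{enumerate}[\rm(i)]
\item $Y(F_P)\ne\varnothing$ for all points $P$ of the closed fiber of some normal proper model.
\item $Y$ has a point over the completion of $F$ at every rank one valuation whose ring contains $T$.
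\item $Y$ extends to a smooth proper scheme over a smooth proper model $\wh X$, and this scheme has a rational section over each component of the closed fiber of $\wh X$.
\end{enumerate}
\end{cor}

\begin{proof}
Let $V\in\VV_F$. It suffices to show that $Y(F_V)\neq\varnothing$. The center $P$ of $V$ on a proper model lies on the closed fiber.

In case (i), Artin approximation \cite{Pop} gives a point over the fraction field of the henselization of $\OO_{\wh X,P}$, and this field embeds in $F_V$. In case (ii), let $W$ be the rank one coarsening of $V$. Since $Y$ is smooth, it has a point over $F_W\subseteq F_V$. In case (iii), the closed fiber is regular, so the Lang--Nishimura Lemma gives a point over $\kappa(P)$. It lifts to $F_V$ by Hensel's Lemma.
\end{proof}

\subsection{Sharpness}

We use the following theorem of Gabber \cite[Appendix]{CT}, which was applied in a similar way in \cite{AS}. Let $k\subset k'$ be algebraically closed fields of characteristic zero, let $X$ be an integral $k$-variety, and let $C$ be an elliptic curve over $k'$ with $j(C)\notin k$. If $\alpha\in H^i(k(X),\Z/2)$ and $\beta\in H^1(C,\Z/2)$ are nonzero, then $\alpha\cup\beta$ is nonzero in $H^{i+1}(k'(X\times C),\Z/2)$.

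\begin{prop}\label{sharp}
For every $K$ and every $d\ge2$ there is a finitely generated extension $F/K$ of transcendence degree $d$ that has
\begin{enumerate}[\rm(i)]
\item a locally solvable conic $Y$ with $N_{d-2}(Y)\ne K_{d-2}(F)$, and
\item a locally split quadratic extension whose norm is not surjective on $K_{d-1}$.
\end{enumerate}
\end{prop}

\begin{proof}
Since $K$ is uncountable, there are $q_1,\dots,q_d\in\mm_T$ that are algebraically independent over $\mathbb Q$. Let $\wh C_i$ be the projective $T$-curve $y^2+xy=x^3+q_i$. The generic fibers $C_i$ are elliptic curves with algebraically independent $j$-invariants. The closed fiber is a cubic with a split node. It has an \'etale double cover consisting of two projective lines that meet in two rational points. This lifts to a finite \'etale cover of $\wh C_i$, whose generic fiber is geometrically connected. Write its function field as $K(C_i)(\sqrt{a_i})$.

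Let $F=K(C_1\times\dots\times C_d)$. Each cover splits over every point of the closed fiber. So by properness and Hensel's Lemma, each $a_i$ is a square in $F_V$ for every $V\in\VV_F$. On the other hand, Gabber's theorem and induction show that $\{a_1,\dots,a_d\}$ is nonzero modulo~$2$.

Let $Y$ be the conic of the quaternion algebra $(a_1,a_2)$. It is locally solvable. By the projection formula, $\{a_1,a_2\}\cdot N_*(Y)$ vanishes modulo~$2$. Hence $\{a_3,\dots,a_d\}\notin N_{d-2}(Y)$. In the same way, $\{a_2,\dots,a_d\}$ is not a norm from $F(\sqrt{a_1})$.
\end{proof}

\section{Applications to algebras, forms and torsors}\label{applications}

In this section $F/K$ is finitely generated of transcendence degree $d\geq 1$.

\subsection{Relation to prior results}

Over a global field, Kato and Saito \cite{KS} proved a Hasse principle for the group $N_1(Y)$ of a smooth proper geometrically integral variety. Over more general fields, equalities $N_q(Y)=K_q(F)$ have been obtained from hypotheses on the dimension of the field: see \cite{Izq} and \cite{GK} for hypersurfaces, and \cite{ILA} for homogeneous spaces. The results here rest on local solvability instead. Since the residue field is arbitrary, $F$ may have infinite cohomological dimension.

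The applications to torsors in \cite{HHK14} concern curves, and they pass through cohomological invariants. For reduced norms this requires square-free index. Parts (a) and (b) of Theorem~\ref{surfaces} concern surfaces and allow any index, including one divisible by the residue characteristic. Other extensions of patching beyond curves over $K$ are given in \cite{Meh2}, around a fiber of a relative analytic curve, and in \cite{HKP}, for the Galois cohomology of curves over semi-global fields.

\subsection{Applications in every dimension}

The main theorem also applies to varieties that are not locally solvable. It shows that their norm groups are determined by local data.

\begin{cor}\label{comparison}
Let $Y$ be a projective homogeneous variety and $Y'$ a smooth geometrically integral variety over $F$. Suppose that there is a rational map $Y'\dashrightarrow Y$ over $F_V$ for every $V\in\VV_F$. Then $N_q(Y')\subseteq N_q(Y)$ for all $q\geq d-1$.
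\end{cor}

\begin{proof}
Let $L/F$ be finite with $Y'(L)\neq\varnothing$. The henselization of $L$ at a member of $\VV_L$ contains some $F_V$. By the Lang--Nishimura Lemma, $Y_L$ is therefore locally solvable. Theorem~\ref{main} gives $K_q(L)=N_q(Y_L)$, and we take norms to $F$.
\end{proof}

\begin{cor}\label{torsors}
Let $G$ be a split connected reductive group, and let $\xi\in H^1(F,G)$ be trivial over every $F_V$. Then $K_{d-1}(F)$ is generated by norms from finite extensions that trivialize $\xi$. Consequently $K_{d-1}(F)$ annihilates the value at $\xi$ of every normalized cohomological invariant of $G$.
\end{cor}

\begin{proof}
Let $B$ be a Borel subgroup and let $Y$ be the twist of $G/B$ by $\xi$. All $B$-torsors over a field are trivial, so $Y$ has a point over a field exactly when $\xi$ is trivial there. Apply Theorem~\ref{main} and the projection formula.
\end{proof}

Let $I(F)$ be the fundamental ideal of the Witt ring $W(F)$.

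\begin{cor}\label{witt}
If $\varphi\in I^2(F)$ is hyperbolic over every $F_V$, then $I^{d-1}(F)\cdot\varphi=0$.
\end{cor}

\begin{proof}
Represent $\varphi$ by a form of dimension at least four, and let $Y$ be one of the two components of its variety of maximal totally isotropic subspaces. Let $q\geq d-1$. Milnor's surjection $K_q/2\to I^q/I^{q+1}$ carries norms to Scharlau transfers \cite{EKM}. By Theorem~\ref{main}, the group $I^q(F)$ is thus generated by $I^{q+1}(F)$ and by transfers from fields over which $\varphi$ is hyperbolic. These transfers annihilate $\varphi$, so $I^q(F)\varphi=I^{q+1}(F)\varphi$. Hence $I^{d-1}(F)\varphi$ lies in every power of $I(F)$. It is zero by the Arason--Pfister theorem.
\end{proof}

\subsection{Function fields of surfaces}

\begin{thm}\label{surfaces}
Suppose that $d=2$, and let $A$ and $B$ be central simple $F$-algebras.
\begin{enumerate}[\rm(a)]
\item If $A$ splits over every $F_V$, then $\Nrd(A^\times)=F^\times$ and $\SK_1(A)=0$.
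\item If $A$ and $B$ generate the same subgroup of $\Br(F_V)$ for every $V$, then $\Nrd(A^\times)=\Nrd(B^\times)$.
\item If a nondegenerate quadratic form of dimension at least three is isotropic over every $F_V$, then its spinor norm is surjective.
\end{enumerate}
\end{thm}

\begin{proof}
The group $N_1$ of the Severi--Brauer variety of $A$ is $\Nrd(A^\times)$; see \cite[\S2.6]{GS}. So (b) follows from Corollary~\ref{comparison}, and the first assertion of (a) is a special case. For (c), the group $N_1$ of the quadric consists of spinor norms by Knebusch's norm principle, and Theorem~\ref{main} applies.

The vanishing of $\SK_1(A)$ follows by an argument of Yanchevski\u\i\ \cite{Yan}, which we recall. The hypothesis of (a) passes to primary components and to finite extensions of $F$. So we may assume that $A$ is a division algebra whose index is a power of a prime $p$, and we use induction on the index over all finite extensions of $F$. There is nothing to prove for index one.

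Let $a\in A^\times$ have reduced norm $1$, and choose a maximal subfield containing $a$. Extensions of degree prime to $p$ induce injections on $\SK_1(A)$. After such an extension, the maximal subfield contains a cyclic extension $L/F$ of degree $p$. Let $\sigma$ generate its Galois group, and let $A'$ be the centralizer of $L$. Then $a\in A'$, and by Hilbert's Theorem~90 we have $\Nrd_{A'}(a)=\sigma(z)/z$ for some $z\in L^\times$. The algebra $A'$ is Brauer equivalent to $A_L$, so the first assertion of (a) gives $z=\Nrd_{A'}(b)$ for some $b$. By the Skolem--Noether theorem, $\sigma$ is induced by conjugation by some $g\in A^\times$. The commutator $gbg^{-1}b^{-1}$ lies in $A'$, where it has the same reduced norm as $a$. By induction $\SK_1(A')=0$, so $a$ is a product of commutators.
\end{proof}

By Proposition~\ref{sharp}, parts (a) and (c) apply to some non-split algebras and some anisotropic forms, for every $K$.

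\begin{cor}
Suppose that $d=2$. Let $A$ and $B$ be central simple $F$-algebras that are Brauer equivalent over every $F_V$, and assume that $B$ has square-free index. Then the Rost invariant
\[H^1(F,\SL_1(A))=F^\times/\Nrd(A^\times)\longrightarrow H^3(F,\mathbb Q/\Z(2)),\qquad c\mapsto(c)\cup[A],\]
is injective.
\end{cor}

\begin{proof}
Suppose that $(c)\cup[A]=0$. By Theorem~\ref{surfaces}(a), the element $c$ is a reduced norm from $A\otimes B^{\mathrm{op}}$. Hence $(c)\cup[B]=0$. Then $c\in\Nrd(B^\times)$ by the theorem of Merkurjev and Suslin \cite[12.2]{MS}, and $c\in\Nrd(A^\times)$ by Theorem~\ref{surfaces}(b).
\end{proof}

\end{document}
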